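# Extinction of very fast diffusion without radial symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<m<(n-2)/n$, rapidly decaying solutions of $u_t=\Delta u^m$ in $\mathbb R^n$ vanish in finite time. Radial solutions do so like a self-similar solution with anomalous exponents. We determine for which $m$ this holds without symmetry. For $m>(n-2)/(n+2)$ it holds for all data in the critical Lebesgue space, in relative error and with a rate. For $m<(n-2)/(n+2)$ the self-similar solution is still stable, but smooth compactly supported data can concentrate at any prescribed number of points. In that range we also obtain exact extinction asymptotics for an open set of data in every smooth bounded domain.

## 1. Introduction

Let $n\ge3$ and
$$m_s=\frac{n-2}{n+2},\qquad m_c=\frac{n-2}{n},\qquad 0<m<m_c,\qquad q_*=\frac{n(1-m)}2>1.$$
We study nonnegative, nontrivial solutions of
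$$u_t=\Delta u^m,\qquad u(\cdot,0)=u_0\in L^{q_*}. \tag{1.1}$$
They vanish at a finite time $T$.

Following King's formal analysis [K], Peletier and Zhang [PZ] (see also [V, Ch. 7]) proved the following. There are exponents with $(1-m)\alpha=1+2\beta$ and a smooth positive radial function $F$ such that
$$\Delta F^m+\alpha F+\beta y\cdot\nabla F=0,\qquad \lim_{|y|\to\infty}|y|^{(n-2)/m}F(y)\in(0,\infty).$$
This gives the *anomalous self-similar solutions*
$$U_{T,\lambda,z}(x,t)=\lambda^{\frac2{1-m}}(T-t)^\alpha F\big(\lambda(T-t)^\beta(x-z)\big).$$
The problem is whether they describe the extinction of general solutions.

**Previous results.** The best results I know are the following; see also the introduction of [JX].

- Galaktionov and Peletier [GP] proved convergence to these solutions in the radial case.
- Del Pino and Sáez [dPS] removed the symmetry assumption, for fast-decaying data, at the single exponent $m=m_s$. There $\beta=0$ and the equation is the conformally invariant Yamabe flow.
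- Data with the slow tail $|x|^{-2/(1-m)}$, which just fail to be in $L^{q_*}$, can converge to Barenblatt solutions instead [DS, BBDGV].
- For the Dirichlet problem with $m<m_s$, Bonforte and Figalli [BF] describe their own estimates as essentially the only available asymptotic results. I know of no extinction profile established for a general domain in this range.

**New results.**

**Theorem 1.** *Let $m_s<m<m_c$. There is $\delta=\delta(n,m)>0$ such that, for every nonzero $0\le u_0\in L^{q_*}(\mathbb R^n)$, there is $\lambda>0$ for which, with $z=0$,*
$$\sup_{x\in\mathbb R^n}\left|\frac{u(x,t)}{U_{T,\lambda,z}(x,t)}-1\right|=O\big((T-t)^\delta\big)\qquad(t\uparrow T). \tag{1.2}$$

The Barenblatt solutions show that $L^{q_*}$ cannot be replaced by weak $L^{q_*}$, or by $L^q$ with $q>q_*$.

**Theorem 2.** *Let $0<m<m_c$. There are $\varepsilon,\delta>0$ such that, if $u_0\ge0$ and $\|u_0-F\|_{q_*}<\varepsilon$, then (1.2) holds for some $\lambda,z$.*

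**Theorem 3.** *Let $0<m<m_s$. Let $\Omega$ be $\mathbb R^n$, or a smooth bounded domain with zero Dirichlet condition. Let $G$ be a finite, possibly trivial, group of isometries preserving $\Omega$. Let $z_0\in\Omega$ have trivial stabilizer, and let $r>0$ be small. Among the nonnegative $G$-invariant data in $L^{q_*}(\Omega)$ there is a nonempty open set for which*
$$\Big\|u(t)-\sum_{g\in G}U_{T,\lambda,gz}(t)\Big\|_{L^\infty(\Omega)}=O\big((T-t)^{\alpha+\delta}\big) \tag{1.3}$$
*with some $\delta,\lambda>0$ and $|z-z_0|<r$.*

By density this open set contains $C_c^\infty$ data. We shall see that $\beta<0$ when $m<m_s$. So if $G$ is generated by a rotation of order $k\ge2$, then $u/\|u\|_\infty$ concentrates at $k$ distinct points, and no single profile describes it.

Together with [dPS], this settles the question: **all solutions with $C_c^\infty(\mathbb R^n)$ data are asymptotic to a single anomalous self-similar solution if and only if $m\ge m_s$.** We do not classify all possible behaviours for $m<m_s$.

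**Method.** The starting point is Hui's treatment [H] of $u_t=\Delta\log u$ in the plane. He avoids a differential Harnack inequality by working with integrated angular averages. He then recovers pointwise information from the Aleksandrov reflection inequality of Aronson and Caffarelli [AC].

We apply the reflection to the integrated quantity itself, the Newtonian potential. There it becomes valid at a positive time with no assumption on the tail (§5). The angular averages then follow the radial flow up to summable errors, and a Lipschitz Lyapunov functional (§4) absorbs these errors. A stability theorem (§3) completes the argument.

The potential equation goes back to Pierre, and its use together with time monotonicity to Bonforte and Vázquez; see [BF]. We also use a quotient of Berryman–Holland type [BH], Pohozaev's identity, Sturm's intersection argument, and improvement by compactness in the style of Allard and Almgren [AA].

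## 2. Preliminaries

Write $\langle x\rangle=(1+|x|^2)^{1/2}$, and write $\asymp$ for two-sided bounds by positive constants. Set
$$\kappa=\frac{2m}{1-m}<n-2,\qquad \eta=\frac{n-2}m-n>0,\qquad\gamma=\alpha-2\beta.$$
Then $(n+\eta)(1-m)=2+\eta$ and $\gamma-\kappa\beta=1/(1-m)$.

### 2.1. The potential

We use the following standard facts for data in $L^1\cap L^\infty$ [HP, DK, V, BF].

- **(F1)** Comparison and $L^1$ contraction hold. Solutions are bounded, continuous for $t>0$, and smooth and positive for $0<t<T$. Smooth positive solutions are real analytic in $x$ [Fr].
- **(F2)** The function $t^{-1/(1-m)}u(x,t)$ is nonincreasing in $t$ (Bénilan–Crandall).
- **(F3)** $T\le C\|u_0\|_{q_*}^{1-m}$.
- **(F4)** If $p>q_*$, then $\|u(t)\|_\infty\le C\|u_0\|_p^{2p\vartheta}t^{-n\vartheta}$, where $\vartheta=1/(2p-n(1-m))$.

For $u_0\in L^{q_*}$, the solution is the increasing limit of the solutions with truncated data $\min(u_0,j)1_{B_j}$.

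Let $\Gamma=(-\Delta)^{-1}$, with the Dirichlet condition if $\Omega$ is bounded. Put $v=u^m$ and $w=\Gamma u$. Then
$$w_t=-v=-(-\Delta w)^m. \tag{2.1}$$
The difference $\omega$ of two potentials satisfies
$$\omega_t=a\Delta\omega,\qquad a=\frac{u_1^m-u_2^m}{u_1-u_2}\ge m\max(u_1,u_2)^{m-1},$$
with $a=mu_1^{m-1}$ where $u_1=u_2>0$. Potentials tend to zero at infinity uniformly in time, so the classical weak maximum principle applies. It requires no upper bound on $a$. In particular, ordered potentials stay ordered, and positive superharmonic functions are barriers for $\omega$.

By (F2) and (2.1), for $0<h\le t/2$,
$$\Big(1-\frac{Ch}t\Big)\frac{w(t)-w(t+h)}h\le v(t)\le\Big(1+\frac{Ch}t\Big)\frac{w(t-h)-w(t)}h . \tag{2.2}$$
Likewise,
$$v(t)\le \frac Ct\,w(0),\qquad w(t)\le (T/t)^{\frac m{1-m}}(T-t)\,v(t). \tag{2.3}$$

On $\mathbb R^n$, if $0\le f\le C\langle x\rangle^{-n-\eta}$, then with $\eta'=\frac12\min(\eta,1)$,
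$$\Gamma f=c_n\|f\|_1|x|^{2-n}+O(|x|^{2-n-\eta'}),\qquad \Gamma f\ge c\langle x\rangle^{2-n}\int f\langle y\rangle^{2-n}dy. \tag{2.4}$$
The expansion may be differentiated once.

**Lemma 2.1.** *Let $0\le u_0\in L^{q_*}(\Omega)$ and $t_0>0$.*

1. *We have $u\le C\langle x\rangle^{-n-\eta}$ for $t\ge t_0$. If $\Omega=\mathbb R^n$, then $u(t)\asymp F$ for each $t\in(0,T)$.*
2. *The map $u_0\mapsto\langle x\rangle^{n-2}w(t_0)$ is continuous from $L^{q_*}$ to $L^\infty$.*

*Proof.* Suppose $u_1(0)\le u_2(0)+f$ with $f\ge0$. Let $0<\epsilon<1$ and $k=(1-\epsilon)^{1-m}$. We claim that
$$w_1(t)\le w_2(kt)\qquad\text{for } t\ge C(\|f\|_{q_*}/\epsilon)^{1-m}. \tag{2.5}$$
By truncation we may assume that all data are bounded with compact support. The function $(1-\epsilon)^{-1}w_2(kt)$ solves (2.1). Let $w_3$ be the potential of the solution with datum $f/\epsilon$. By concavity of $s\mapsto s^m$, the convex combination $w_2(kt)+\epsilon w_3(t)$ is a supersolution, so it lies above $w_1$. Now (F3) gives (2.5).

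For (1), take $u_1=u$ and let $u_2(0)$ be a sufficiently high truncation of $u_0$. Then $w(t_0/2)\le w_2(0)\le C\langle x\rangle^{2-n}$. Applying (2.3) to the approximating solutions from time $t_0/2$ gives the upper bound. The lower bound follows from (2.3) and (2.4).

For (2), fix $k$. If $u_1(0)$ is close enough to $u_0$, then (2.5) gives $w(t_0/k)\le w_1(t_0)\le w(kt_0)$. Since $|w_t|\le C\langle x\rangle^{2-n}$ near $t_0$, we conclude by letting $k\uparrow1$. ∎

**Lemma 2.2.** *On $\mathbb R^n$ let $E=\int uv$, $H=\int uw$ and $J=EH^{-(1+m)/2}$. For almost every $t\in(0,T)$,*
$$\big(H^{\frac{1-m}2}\big)'=-(1-m)J,\qquad (\log J)'\le-\frac{\mu^2}{\sup_x|x|^2u^{1-m}},\qquad \mu=\frac{n-2}2-\frac{nm}{1+m}.$$
*The constant $\mu$ vanishes only for $m=m_s$.*

*Proof.* The decay in Lemma 2.1 justifies the following integrations by parts, using cutoffs. Both $H$ and $E$ are locally absolutely continuous, with $H'=-2E$ and $E'=-(1+m)\int|\nabla v|^2$. With $\varphi=v-(E/H)w$, this gives
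$$(\log J)'=-(1+m)\|\nabla\varphi\|_2^2/E.$$
Moreover $\int u\,x\cdot\nabla v=-\frac{nm}{1+m}E$ and $\int u\,x\cdot\nabla w=-\frac{n-2}2H$. Hence
$$\mu^2E^2=\Big(\int u\,x\cdot\nabla\varphi\Big)^2\le \sup(|x|^2u^{1-m})\,E\,\|\nabla\varphi\|_2^2.\qquad∎$$

### 2.2. The profile

Let $\Psi$ be the Newtonian potential of $F$. Put $\rho=|y|$ and $q=-\rho\Psi'/\Psi\in(0,n-2)$. The potential of $U_{T,\lambda,z}$ is
$$W_{T,\lambda,z}=\lambda^\kappa(T-t)^\gamma\Psi\big(\lambda(T-t)^\beta(x-z)\big).$$
We have $|\nabla^j\Psi|\le C\langle y\rangle^{2-n-j}$ for $j\le2$. Equation (2.1) reads $F^m=(\gamma-\beta q)\Psi$. Since $F^m\asymp\Psi$,
$$\gamma-\beta q\asymp1. \tag{2.6}$$

**Lemma 2.3.**

1. *If $m\ne m_s$, then $\beta$ has the sign of $m-m_s$.*
2. *$F'<0$ for $\rho>0$.*
3. *The function $\xi=\log\frac q{n-2-q}$ satisfies $\rho\xi'\ge c>0$.*

*Proof.* (1) Along $U$ we have $J=c(T-t)^{\beta(n+2)(m-m_s)/2}$. By Lemma 2.2 this is strictly decreasing in $t$.

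(2) If $\alpha\le0$, the strong maximum principle would forbid a maximum of $F$. So $\alpha>0$. Every critical point of $F(\rho)$, including $0$, is then a strict maximum, so there is no critical point other than $0$.

(3) Let a dot denote $\rho\,d/d\rho$, and put $Z=\rho^2F/\Psi$. Then
$$\dot q=Z-q(n-2-q),\qquad \frac{\dot Z}Z=\frac{1-m}m(\kappa-q)-\frac{\beta\dot q}{m(\gamma-\beta q)}.$$
Thus $(q,\dot q)$ is an orbit of a smooth autonomous planar system. It is not periodic, since $q$ goes from $0$ to $n-2$. Initially $\dot q>0$.

Suppose $\dot q$ has a first zero, at which $q=q_1$. The point $(\kappa,0)$ is an equilibrium, so $q_1\ne\kappa$. Hence $\ddot q\neq0$ there, and $q$ has a strict maximum. Later $q$ returns to $q_1$ for a first time. Consider the last increasing arc before this return. In the $(q,\dot q)$ plane it starts on the axis $\dot q=0$, below the initial arc, and it ends on or above the initial arc. The two arcs meet, so the orbit is periodic. This contradiction shows $\dot q>0$.

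Finally, $\xi=\log(P/N)$, where
$$P=-\rho\Psi'=\rho^{2-n}\int_0^\rho F s^{n-1}ds,\qquad N=(n-2)\Psi+\rho\Psi'=\int_\rho^\infty Fs\,ds. \tag{2.7}$$
So $\dot\xi=\rho^2F/P+\rho^2F/N-(n-2)$. This tends to $2$ at $0$ and to $\eta$ at infinity. ∎

Given parameters $\pi=(T,\lambda,z)$ and $t_0<T$, put $\theta=T-t_0$ and $\ell=\lambda\theta^\beta$. *Normalization at $(t_0,\pi)$* is the map
$$w\longmapsto\lambda^{-\kappa}\theta^{-\gamma}w(z+x/\ell,\ t_0+\theta t).$$
It preserves (2.1) and sends $W_{T',\lambda',z'}$ to $W_{(T'-t_0)/\theta,\ \lambda'/\lambda,\ \ell(z'-z)}$.

Every function $A\Psi(\ell x)$ equals $W_{T,\lambda,0}(\cdot,0)$ for exactly one pair $(T,\lambda)$. Here $T=(A\ell^{-\kappa})^{1-m}$, and $\log\lambda$ is linear in $(\log A,\log\ell)$.

## 3. Stability

Fix $\sigma$ with $\max\{nm,\frac{n-2}2\}<\sigma<n-2$. Then $\sigma(1-m)/m>2$. Let $\chi=(n-2-\sigma)/2$. Write $U$, $W$ and $\partial_\pi W$ for the self-similar solution, its potential and its parameter derivatives at $\pi=(1,1,0)$.

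### 3.1. The linearized equation

**Lemma 3.1.** *There are $\nu,C_0>0$ with the following property. Suppose $\omega_t=mU^{m-1}\Delta\omega$ and $|\omega|\le\langle x\rangle^{-\sigma}$ on $\mathbb R^n\times(0,1)$. Then some $\mathbf c\in\mathbb R^{n+2}$ with $|\mathbf c|\le C_0$ satisfies*
$$|\omega-\mathbf c\cdot\partial_\pi W|\le C_0(1-t)^{\gamma+\nu}\langle(1-t)^\beta x\rangle^{-\sigma}\qquad(3/4\le t<1).$$

*Proof.* Write $\omega=(1-t)^\gamma\phi(y,\tau)$, with $y=(1-t)^\beta x$ and $\tau=-\log(1-t)$. Then
$$\phi_\tau=L\phi:=D\Delta\phi+\beta y\cdot\nabla\phi+\gamma\phi,\qquad D=mF^{m-1}\asymp\langle y\rangle^{2+\eta}.$$
The function $B(\rho)=\int_0^\rho\beta s/D(s)\,ds$ is bounded. So $L$ is self-adjoint on $\mathcal H=L^2(e^BD^{-1}dy)$, with quadratic form
$$Q(\phi)=-\int|\nabla\phi|^2e^B+\gamma\|\phi\|_{\mathcal H}^2,\qquad\phi\in\dot H^1.$$
By Hardy's inequality and $\eta>0$, the embedding $\dot H^1\subset\mathcal H$ is compact. The spectrum is therefore discrete.

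Differentiating $W$ in $T,\lambda,z$ gives the eigenfunctions
$$F^m,\qquad(\kappa-q)\Psi,\qquad\partial_i\Psi,$$
with eigenvalues $1,0,-\beta$. Let $\mathcal Z$ be their span. We show that all eigenvalues on $\mathcal Z^\perp$ are negative.

On spherical harmonics of degree $j$, the operator is $L_j=L_0-j(j+n-2)D/\rho^2$. Let $Q_j$ be its form. We use Jacobi's inequality: if $\psi>0$ on an interval, then $Q_j(f)\le\langle (L_j\psi/\psi)f,f\rangle_{\mathcal H}$ for test functions $f$ on that interval.

*Degree 0.* By Lemma 2.3, $(\kappa-q)\Psi$ has exactly one zero $\rho_0$. Jacobi's inequality on both sides of $\rho_0$ gives $Q_0\le0$ on the hyperplane $\{f(\rho_0)=0\}$. Thus $1$ is the only positive eigenvalue. Radial eigenvalues are simple, so all eigenvalues other than $1$ and $0$ are negative.

*Degree 1.* On the same hyperplane, $Q_1(f)<Q_0(f)\le0$ for $f\ne0$. So all eigenvalues except the top one are negative. The top eigenfunction is $\Psi'$, since it has one sign.

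*Degree at least 2.* Put $\psi=-\Psi'>0$, so that $L_1\psi=-\beta\psi$. Direct calculation gives
$$L_2(\rho\psi)=\rho L_1\psi+\beta\rho\psi+2D\rho\,(\psi/\rho)'=2D\rho\,(\psi/\rho)'.$$
Now $n\psi/\rho$ is the mean of $F$ over $B_\rho$, which has negative derivative. Jacobi's inequality gives $Q_j(f)\le Q_2(f)<0$ for $f\neq0$.

Hence $L\le-\nu<0$ on $\mathcal Z^\perp$.

Since $2\sigma>n-2$, we have $\phi(\tau)\in\mathcal H$. In the energy estimate with a cutoff at radius $R$, the error is $O(R^{n-2-2\sigma})\to0$. Thus $\phi$ is the semigroup solution. Let $\phi^\perp$ be its component in $\mathcal Z^\perp$. The other component corresponds to $\mathbf c\cdot\partial_\pi W$ with $|\mathbf c|\le C$.

We have $\|\phi^\perp\|_{\mathcal H}\le Ce^{-\nu\tau}$. Interior estimates give the same decay pointwise on a fixed ball. Outside a sufficiently large ball, $L\langle y\rangle^{-\sigma}\le-\nu\langle y\rangle^{-\sigma}$. The maximum principle now gives $|\phi^\perp|\le Ce^{-\nu\tau}\langle y\rangle^{-\sigma}$ everywhere. ∎

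### 3.2. The nonlinear equation

We treat two cases together:

- **(A)** $\Omega=\mathbb R^n$, $G$ is trivial, and $0<m<m_c$.
- **(B)** $\Omega$ and $G$ are as in Theorem 3, $u$ is $G$-invariant, and $m<m_s$, so that $\beta<0$.

Let $d(z)$ be the minimum of $\operatorname{dist}(z,\partial\Omega)$ and the numbers $|gz-z|$, $g\ne\mathrm{id}$. In case (A), $d=\infty$.

For arbitrary parameters $\pi=(T,\lambda,z)$ and $t<T$, put $\ell=\lambda(T-t)^\beta$ and
$$\mathcal E(t,\pi)=\sup_{x\in\Omega}\frac{\big|w-\sum_gW_{T,\lambda,gz}\big|(x,t)}{\lambda^\kappa(T-t)^\gamma\sum_g\langle\ell(x-gz)\rangle^{-\sigma}}+(\ell\, d(z))^{-\chi}.$$
Here $T$ need not be the extinction time of $u$. The quantity $\mathcal E$ is invariant under normalization. Solutions in this subsection start from data in $L^1\cap L^\infty$.

**Lemma 3.2.** *There are $\theta_0\in(0,1/4)$ and $\epsilon_0>0$, depending only on $n,m,|G|$, with the following property. If $\epsilon=\mathcal E(0,(1,1,0))\le\epsilon_0$, then some $\pi'$ satisfies*
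$$|\pi'-(1,1,0)|\le C_0\epsilon,\qquad\mathcal E(1-\theta_0,\pi')\le\epsilon/2.$$

*Proof.* Choose $\theta_0$ with $C_0\theta_0^\nu\le1/8$. In case (B) require also $\theta_0^{|\beta|\chi}\le1/8$. Put $t_1=1-\theta_0$, $z_g=g(0)$, and
$$\Sigma=\sum_g\langle x-z_g\rangle^{-\sigma},\qquad\Sigma'=\sum_g\langle x-z_g\rangle^{2-n},\qquad\varrho=\min_g\langle x-z_g\rangle.$$
Then $\Sigma\asymp\varrho^{-\sigma}$, $-\Delta\Sigma\ge c\varrho^{-\sigma-2}$ and $-\Delta\Sigma'\ge c\varrho^{-n-2}$.

*A priori bound.* Let $U_g,W_g$ be the translates of $U,W$ to $z_g$. Put $\hat U=\sum U_g$ and $\omega=w-\sum W_g$. Then
$$\omega_t=a\Delta\omega+f,\qquad a=\frac{u^m-\hat U^m}{u-\hat U},\qquad f=\sum U_g^m-\hat U^m.$$
At each point, $f$ lies between $0$ and the sum of the $U_g^m$ over all centres except a nearest one. Those centres are at distance at least $d(0)/2$. Hence, on each interval $[0,t_2]$ with $t_2<1$,
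$$0\le f\le Cd(0)^{-2\chi}\Sigma\le C\epsilon^2\Sigma.$$
Similarly $|\omega|\le C\epsilon^2\Sigma$ on $\partial\Omega$. The maximum principle gives
$$|\omega|\le(\epsilon+C(t_2)\epsilon^2)\Sigma\qquad(0\le t\le t_2). \tag{3.1}$$

*Tails.* On $[1/2,t_1]$, (2.3) gives $u^m\le C\Sigma$. Thus $a\ge c\varrho^{\sigma(1-m)/m}$, and this exponent exceeds $2$. For every $K$ there is therefore $C_K$ such that
$$\zeta=e^{-K(t-1/2)}\Sigma+C_K\Sigma'$$
satisfies $\zeta_t\ge a\Delta\zeta$. Indeed, $-a\Delta\Sigma\ge K\Sigma$ for large $\varrho$, and the second term handles bounded $\varrho$. For small $\epsilon$ it follows that
$$|\omega(t_1)|\le2\epsilon\big(e^{-K/4}\Sigma+C_K\Sigma'\big)+C\epsilon^2\Sigma. \tag{3.2}$$

*Compactness.* The case $\epsilon=0$ follows from (3.1). Suppose the lemma fails along a sequence with $0<\epsilon_j\to0$. Then $d_j(0)\to\infty$. By (3.1) and (2.2), $u_j\to U$ locally uniformly in $\mathbb R^n\times(0,1)$. Hence $a_j\to mU^{m-1}$ locally uniformly.

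By interior $W^{2,1}_p$ estimates, a subsequence of $\omega_j/\epsilon_j$ converges locally uniformly to a function satisfying the hypotheses of Lemma 3.1. Take $\mathbf c$ from that lemma and put $\pi_j'=(1,1,0)+\epsilon_j\mathbf c$. By Taylor's formula, the new error at time $t_1$ is
$$\omega_j-\epsilon_j\sum_g(\mathbf c\cdot\partial_\pi W)(g^{-1}x,t_1)+O(\epsilon_j^2\Sigma_j').$$
Divide this by $\epsilon_j$ and by the weight in $\mathcal E(t_1,\pi_j')$, which is comparable to $\Sigma_j$.

- On $\{\varrho\le R\}$, Lemma 3.1 and $G$-invariance bound the result by $C_0\theta_0^\nu+o(1)$.
- On $\{\varrho\ge R\}$, it is at most $1/8+o(1)$ if first $K$ and then $R$ are chosen large. This uses (3.2) and $|\partial_\pi W|\le C\langle x\rangle^{2-n}$.

The distance term in $\mathcal E(t_1,\pi_j')$ is at most $(1/8+o(1))\epsilon_j$. So $\mathcal E(t_1,\pi_j')\le(1/4+o(1))\epsilon_j$, a contradiction. ∎

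**Proposition 3.3.** *After decreasing $\epsilon_0$, suppose $\mathcal E(t_0,\pi_0)<\epsilon_0$ for some $t_0$ and $\pi_0=(T_0,\lambda_0,z_0)$. Then (1.3) holds for some $\lambda,z$, with $\delta=\delta(n,m,|G|)$. In case (A), (1.2) holds too.*

*If $\beta>0$ we may take $z=0$. If $\beta\le0$, then $|z-z_0|\le C\lambda_0^{-1}(T_0-t_0)^{-\beta}$.*

*Proof.* Normalize and apply Lemma 3.2 repeatedly. This gives $t_k$ and $\pi_k$ with $\mathcal E(t_k,\pi_k)\le2^{-k}\epsilon_0$. Put $\tau_k=T_k-t_k$ and $\ell_k=\lambda_k\tau_k^\beta$. Then $t_{k+1}=T_k-\theta_0\tau_k$, and
$$\frac{|T_{k+1}-T_k|}{\tau_k}+\Big|\frac{\lambda_{k+1}}{\lambda_k}-1\Big|+\ell_k|z_{k+1}-z_k|\le C2^{-k}\epsilon_0.$$
Thus $\tau_k\asymp\theta_0^k\tau_0$ and $\ell_k\asymp\theta_0^{k\beta}\ell_0$. Moreover $T_k\to T$ and $\lambda_k\to\lambda>0$, and both $|T-T_k|/\tau_k$ and $|\lambda/\lambda_k-1|$ are $O(2^{-k})$. Since $\sup w(t_k)\asymp\tau_k^\gamma$, and $\gamma>0$ by (2.6), $T$ is the extinction time.

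If $\beta\le0$, then $z_k\to z$ and $\ell_k|z_k-z|\le C2^{-k}$. If $\beta>0$, put $z=0$. Then
$$\ell_k|z_k|\le\ell_k|z_0|+C\sum_{j<k}2^{-j}\theta_0^{(k-j)\beta},$$
which also decays geometrically. So with $\pi=(T,\lambda,z)$ we have $\mathcal E(t,\pi)\le C(T-t)^{\delta}$ at the times $t_k$. By (3.1), this extends to all $t$ near $T$.

Normalize at $(t',\pi)$, with $t'$ near $T$, and put $\epsilon=C(T-t')^\delta$. Then $|w-\sum W_g|\le\epsilon\Sigma$ on $[0,3/4]$. Use (2.2) with $h=\sqrt\epsilon$, the bound $|W_{tt}|\le C\langle x\rangle^{2-n}$, and the bound on $f$. On $[1/4,5/8]$ we obtain
$$|u^m-\hat U^m|\le C\sqrt\epsilon\,\Sigma,\qquad\text{hence}\qquad|u-\hat U|\le C\sqrt\epsilon\,\Sigma^{1/m}.$$
This is (1.3), with a smaller $\delta$.

In case (A), since $\sigma/m>n$, taking potentials gives $|w-W|\le C\sqrt\epsilon\langle x\rangle^{2-n}$. Applying (2.2) again with $h=\epsilon^{1/4}$ gives $|u^m-U^m|\le C\epsilon^{1/4}U^m$ at $t=1/2$. This is (1.2), again with a smaller $\delta$. ∎

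**Proof of Theorem 2.** For $u_0=F$ we have $\mathcal E(1/2,(1,1,0))=0$. Apply Lemma 2.1(2) and Proposition 3.3. ∎

**Proof of Theorem 3.** Take $u_0=\sum_gU_{1,\lambda_0,gz_0}(\cdot,0)$, restricted to $\Omega$. After normalization, $\omega(\cdot,0)$ is harmonic. It vanishes if $\Omega=\mathbb R^n$, and otherwise its boundary values are at most $C(\lambda_0d(z_0))^{-2\chi}\Sigma$ in absolute value. Hence $\mathcal E(0,(1,\lambda_0,z_0))\to0$ as $\lambda_0\to\infty$.

For large $\lambda_0$, Lemma 3.2 gives $\mathcal E(1-\theta_0,\pi')<\epsilon_0$. By Lemma 2.1(2), this is an open condition on the datum. Proposition 3.3 then gives (1.3), with $|z-z_0|\le C/\lambda_0<r$. ∎

## 4. A Lipschitz Lyapunov functional for radial solutions

From now on $\Omega=\mathbb R^n$ and $G$ is trivial. We use Sturm's principle in the following form.

**(S)** *Let $\omega$ be the difference of two radial potentials, and let $t_1<t_2$. Every alternating sequence of strict signs taken by $\omega(\cdot,t_2)$ at increasing radii is also taken by $\omega(\cdot,t_1)$.*

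Indeed, by the maximum principle each component of $\{\omega\ne0\}$ in $[0,\infty)\times[t_1,t_2]$ reaches $t=t_1$. Paths in components of opposite sign cannot cross.

Let $f\asymp F$ be continuous and radial, and write $\mathcal W(r,\theta,\lambda)=\lambda^\kappa\theta^\gamma\Psi(\lambda\theta^\beta r)$. For each $r>0$ there is exactly one function $A\Psi(\ell\,\cdot)$ with the same value and derivative as $\Gamma f$ at $r$. It is determined by
$$\xi(\ell r)=\log\frac{P_f(r)}{N_f(r)},\qquad A=\frac{\Gamma f(r)}{\Psi(\ell r)}, \tag{4.1}$$
where $P_f,N_f$ are defined as in (2.7) with $f$ in place of $F$. Write this function as $\mathcal W(\cdot,\theta,\lambda)$, and define
$$\Lambda_f(r)=\log\lambda,\qquad\mathcal B(f)=\sup_{r>0}|\Lambda_f(r)|.$$

**Lemma 4.1.**

1. *$|\mathcal B(f)-\mathcal B(\tilde f)|\le C\|\log(f/\tilde f)\|_\infty$, with $C=C(n,m)$. Since $\mathcal B(F)=0$, it follows that $\mathcal B(f)<\infty$.*
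2. *$\mathcal B$ is nonincreasing along radial solutions before extinction.*
3. *Suppose a solution, not necessarily radial, satisfies $f/2\le u(t)\le2f$ with $\mathcal B(f)\le B$. Then $w(t)\asymp W_{T,1,0}(t)$, where $T$ is its extinction time. The constants depend only on $n,m,B$.*

*Proof.* (1) The quantities $P_f$, $N_f$ and $\Gamma f$ are positive linear functionals of $f$. So their logarithms change by at most $\|\log(f/\tilde f)\|_\infty$. By (4.1), Lemma 2.3(3) and $0<q<n-2$, both $\log\ell$ and $\log A$ change by at most a fixed multiple of this. The same then holds for $\log\lambda$.

(2) We have
$$\frac{\partial\log\mathcal W}{\partial\log\theta}=\gamma-\beta q\asymp1,\qquad\frac{\partial\log\mathcal W}{\partial\log\lambda}=\kappa-q. \tag{4.2}$$
Thus the equation $\Gamma f(r)=\mathcal W(r,\Theta_\lambda(r),\lambda)$ defines $\Theta_\lambda(r)>0$. Put $\rho=\lambda\Theta_\lambda(r)^\beta r$. Differentiating in $r$ shows that $\Theta_\lambda'(r)$ has the sign of $q(\rho)+r(\Gamma f)'/\Gamma f$. This expression vanishes when $\log\lambda=\Lambda_f(r)$. It is strictly increasing in $\lambda$, because
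$$\frac{\partial\log\rho}{\partial\log\lambda}=\frac{\gamma-\beta\kappa}{\gamma-\beta q}>0.$$
So $\Theta_\lambda'(r)$ has the sign of $\log\lambda-\Lambda_f(r)$.

Consequently $\sup\Lambda_f\le\log\lambda$ if and only if $\Theta_\lambda$ is nondecreasing. This holds if and only if there is no $\theta$ for which $\Gamma f-\mathcal W(\cdot,\theta,\lambda)$ takes the signs $(+,-)$ in that order. By (S), the last property is preserved by the flow. The same argument applies to $\inf\Lambda_f$.

(3) Let $\Theta_\pm$ correspond to $\lambda=e^{\pm B}$. Then $\Theta_+$ is nondecreasing and $\Theta_-$ is nonincreasing. By (4.2), $\Theta_+\asymp\Theta_-$. Both are therefore comparable to one constant $\theta$. Using (4.2) again,
$$\mathcal W(\cdot,\theta/C,1)\le w(t)\le\mathcal W(\cdot,C\theta,1).$$
Comparison gives $\theta/C\le T-t\le C\theta$, and the claim follows. ∎

The next statement is a form of the radial theorem of [GP]. We prove it in the generality we need.

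**Lemma 4.2.** *For a radial solution with extinction time $T$, there is $\lambda_*>0$ such that $\mathcal E(t,(T,\lambda_*,0))\to0$ as $t\uparrow T$.*

*Proof.* By Lemmas 2.1 and 4.1, $w\asymp W_{T,1,0}$ uniformly near $T$. Then (2.2) and (2.3) give $u\asymp U_{T,1,0}$.

Fix $t_0\in(0,T)$. For all $\lambda$ but one, $u(t_0)$ and $U_{T,\lambda,0}(t_0)$ have different masses. By (2.4) and analyticity, $w-W_{T,\lambda,0}$ then has finitely many zeros in $r$ at time $t_0$. By (S), its sequence of signs is eventually constant. So its value at $r=0$ is eventually nonnegative or eventually nonpositive. As this holds for all $\lambda$ but one, $(T-t)^{-\gamma}w(0,t)$ converges. Call the limit $\lambda_*^\kappa\Psi(0)$.

Normalize at $(t,(T,\lambda_*,0))$ and let $t\uparrow T$. By the two-sided bounds, subsequences converge smoothly on compact subsets of $\mathbb R^n\times(0,1)$. For any limit $w_\infty$, the radial function $\omega=w_\infty-W$ satisfies $\omega_t=a\Delta\omega$ with $a$ smooth and positive. Also $\omega(0,t)\equiv0$.

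If $\omega=c(t)r^{2j}+O(r^{2j+2})$ with $j\ge1$, the terms of order $r^{2j-2}$ in the equation give $c\equiv0$. So $\omega$ vanishes to infinite order at $r=0$, and $\omega\equiv0$ by analyticity. Finally, the uniform bound $C\langle x\rangle^{2-n}$ turns local convergence into convergence with the weight $\langle x\rangle^\sigma$. ∎

## 5. Reflection and asymptotic symmetry

Assume now that $m_s<m<m_c$, so $\beta>0$. By Lemma 2.1, after shifting time, $u\le C\langle x\rangle^{-n-\eta}$ for all $t\ge0$. Constants may now depend on the solution. A bar denotes the average over spheres centred at $0$.

**Lemma 5.1.** *There is $R_0$ such that, for $T/2\le t<T$,*
$$w(y,t)\le w(x,t)\qquad\text{whenever }|y|\ge|x|+2R_0. \tag{5.1}$$
*Consequently $w(\cdot,t)$ attains its maximum in $\overline B_{2R_0}$, and*
$$\big|\log\big(w(x,t)/\bar w(|x|,t)\big)\big|\le C/|x|\qquad(|x|\ge4R_0). \tag{5.2}$$

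*Proof. Step 1: the angular variation gains one power of decay.* Let $e$ be a unit vector, and let $x^*$ be the reflection of $x$ in $e^\perp$. On the half-space $x\cdot e>0$, put $\omega=w(x,t)-w(x^*,t)$ and $r=|x|$. Then $\omega_t=a\Delta\omega$ with $a\ge c_0r^{2+\eta}$. Integrating $|\nabla w|\le Cr^{1-n}$ along a great circle gives $|\omega(x,0)|\le C(x\cdot e)r^{1-n}$.

Consider
$$\zeta=(x\cdot e)r^{-n}k,\qquad k(r,t)=(r^{-\eta}+ct)^{-1/\eta}.$$
The function $k$ is increasing and concave in $r$, and $k_t=-\frac c\eta r^{1+\eta}k_r$. Also
$$\Delta\zeta=(x\cdot e)r^{-n}\Big(k_{rr}-\frac{n-1}rk_r\Big).$$
So $\zeta_t\ge a\Delta\zeta$ if $c=(n-1)\eta c_0$. The singularity at the origin is harmless, since $\zeta\ge0$ and $\omega(0,t)=0$. Hence $|\omega|\le C\zeta$. At $t=T/2$ the function $k$ is bounded, and we obtain
$$|w(x)-w(y)|\le C|x-y|\,|y|^{-n}\qquad\text{if }|x|=|y|. \tag{5.3}$$

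*Step 2: reflection in distant planes.* Still at $t=T/2$, (2.4) gives $r_1$ such that $-w_r\ge cr^{1-n}$ for $r\ge r_1$. Take a plane at distance $d\ge R_0$ from the origin. Let $y$ lie on its far side, and let $x$ be the reflection of $y$. Then $|y|^2-|x|^2=2d|x-y|$.

If $|x|\le r_1$, then $w(y)\le w(x)$ once $R_0$ is large. Otherwise put $x'=|y|x/|x|$, so that $|x'-y|\le2|x-y|$. By (5.3),
$$w(x)-w(y)\ge c|y|^{1-n}(|y|-|x|)-C|x'-y||y|^{-n}\ge(cd-2C)|x-y||y|^{-n}.$$
This is nonnegative for large $R_0$. Comparison in the half-space preserves the inequality for $t\ge T/2$.

As in [AC, H], if $|y|\ge|x|+2R_0$, then the plane bisecting $x$ and $y$ has distance at least $R_0$ from the origin. This proves (5.1).

Finally, (5.1) gives $\bar w(r+2R_0)\le w(x)\le\bar w(r-2R_0)$ for $|x|=r\geq 4R_0$. A positive radial superharmonic function is nonincreasing, and its product with $r^{n-2}$ is nondecreasing. Applying this to $\bar w$ gives (5.2). ∎

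The next lemma says that the solution spreads at a power rate, so the fixed length $R_0$ becomes negligible.

**Lemma 5.2.** *There is $c_1\in(0,1]$ such that, for $t$ near $T$,*
$$\|u(t)\|_\infty^{1-m}\le C(T-t)^{1+c_1},\qquad (T-t)^C\le\langle x\rangle^{n-2}v(x,t)\le C.$$

*Proof.* Put $\theta=T-t$. By Lemma 2.2, $J$ is nonincreasing and $H^{(1-m)/2}\le\theta J$. Thus $E\le J^{2/(1-m)}\theta^{(1+m)/(1-m)}$. Since $m>m_s$, we have $1+m>q_*$. Applying (F4) with $p=1+m$ from time $t-\theta$ gives
$$\|u(t)\|_\infty^{1-m}\le C\theta\,J(t-\theta)^c \tag{5.4}$$
for some $c>0$.

Let $r=|x|\ge4R_0$. By (5.2) and superharmonicity,
$$w(y,t)\ge c\,w(x,t)\min\{1,(r/|y|)^{n-2}\}\ge c'w(x,t)\Psi(y/r)\qquad\text{for all }y.$$
The right side is a self-similar potential with remaining lifetime $(c'w(x,t)r^\kappa)^{1-m}$. By comparison, this lifetime is at most $\theta$. So $w\le C\theta^{1/(1-m)}r^{-\kappa}$, and (2.2) with $h=\theta$ gives $|x|^2u^{1-m}\le C\theta$. For $|x|\le4R_0$ the same bound follows from (5.4).

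Lemma 2.2 now gives $(\log J)'\le-c/\theta$. Hence $J\le C\theta^c$, and (5.4) yields the first assertion.

The upper bound in the second assertion is already known. For the lower bound, (F3) and the decay of $u$ give, for every $R\ge1$,
$$c\theta^{n/2}\le\int u^{q_*}\le C\int u\le CR^{n-2}\int u\langle y\rangle^{2-n}dy+CR^{-\eta}.$$
Choose $R$ to be a large power of $1/\theta$. Then (2.4) and (2.3) give the lower bound. ∎

We have no upper bound on $-u_t/u$ at this stage. Instead we transfer the symmetry of $w$ to $u$ at most times, by a pigeonhole argument.

**Lemma 5.3.** *Fix $0<b\le c_1/15$. For small $\theta$ put $\epsilon=\theta^b$ and $h=\epsilon^3\theta$. For every $t\in I=[T-2\theta,T-\theta]$ outside a set of measure $o(\theta)$,*
$$\Big|\log\frac{u(x,s)}{u(y,s')}\Big|\le C\epsilon\qquad\text{whenever }|x|=|y|\text{ and }s,s'\in[t-h,t+h].$$

*Proof.* All times below lie in $I'=[T-3\theta,T-\theta/2]$. There $w\le C\theta v$ by (2.3).

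We construct at most $C|\log\theta|/\epsilon$ positive functions $\phi(s)$ with two properties.

(i) Each $\log\big(s^{-m/(1-m)}\phi(s)\big)$ is nonincreasing on $I'$, with total variation at most $C|\log\theta|$.

(ii) For each $r\ge0$ there are one of these functions and a constant $c_r>0$ such that, for $|x|=r$ and $s$ within $h$ of $I$,
$$(1-C\epsilon)\phi(s+h)-C\epsilon\phi(s-h)\le c_rv(x,s)\le(1+C\epsilon)\phi(s-h). \tag{5.5}$$

For each function below, (i) follows from (F2) and Lemma 5.2. Put $R=\epsilon^{-4}$ and $R'=\theta^{-K}$, where $K$ is a large constant.

*Inner region: $r\le R$.* Take $\phi(s)=\max_{|x|\le R}v(x,s)$. The maximum of $w$ lies in $B_R$, so (2.2) gives
$$\|v(s)\|_\infty\le Ch^{-1}\max w(s-h)\le C\epsilon^{-3}\phi(s-h).$$
The nonnegative function $\max w-w$ has Laplacian $u$ and vanishes at a point of $B_R$. The elliptic Harnack inequality with right-hand side, together with Lemma 5.2, gives
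$$\operatorname{osc}_{B_R}w(s)\le CR^2\|u(s)\|_\infty\le C\epsilon^{-11}\theta^{1+c_1}\phi(s-h)\le C\epsilon h\,\phi(s-h).$$
Now compare the difference quotients of $w$ over $[s,s+h]$ at $x$ and at a point where $\phi(s+h)$ is attained. By (2.2) this gives the lower bound in (5.5), with $c_r=1$. The upper bound follows from (F2).

*Middle region: $R\le r\le R'$.* By (5.2),
$$|w(x,s)-\bar w(r,s)|\le C\bar w(r,s)/R\le C\epsilon h\,\bar v(r,s).$$
Inequality (2.2) holds both at $x$ and for averages. So (5.5) holds with $\bar v(r,\cdot)$ in place of $\phi$.

It remains to reduce to finitely many radii. By (F2), $\Delta v=u_t\le C_1u$. Thus $\bar v+C_1\bar w=(1+O(\theta))\bar v$ is positive, radial and superharmonic. Its logarithm is therefore $(n-2)$-Lipschitz in $\log r$. So it suffices to use the functions $\phi=\bar v(r_j,\cdot)$, with $r_j=Re^{j\epsilon}\le R'$.

*Outer region: $r\ge R'$.* Take $\phi=(R')^{n-2}\bar v(R',\cdot)$ and $c_r=r^{n-2}$. By (2.4) and Lemma 5.2, for large $K$,
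$$\big|r^{n-2}w(x,s)-(R')^{n-2}\bar w(R',s)\big|\le C(R')^{-\eta'}\le\epsilon h\,\phi(s).$$
Again (2.2) gives (5.5).

*Selection of times.* Let $\psi$ be one of the monotone functions in (i). Then
$$\int_I\big(\psi(t-2h)-\psi(t+2h)\big)\,dt\le Ch|\log\theta|.$$
So the integrand exceeds $\epsilon$ on a set of measure at most $Ch|\log\theta|/\epsilon$. The union of these sets has measure at most $C\epsilon\theta\log^2\theta=o(\theta)$. For $t$ outside the union, every $\log\phi$ oscillates by at most $C\epsilon$ on $[t-2h,t+2h]$. The conclusion now follows from (5.5). ∎

## 6. Proof of Theorem 1

**Step 1: the functional is bounded on the angular averages.** Put $b=c_1/15$ and $\theta_k=4^{-k}$. For large $k$, choose $t_k\in[T-2\theta_k,T-\theta_k]$ at which Lemma 5.3 holds for both exponents $b$ and $b/4$. Put $f_k=\bar u(\cdot,t_k)$. Then $f_k\asymp F$ for each $k$, and
$$e^{-\epsilon_k}u(t_k)\le f_k\le e^{\epsilon_k}u(t_k),\qquad\epsilon_k=C\theta_k^b.$$

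Let $u_k$ be the radial solution with $u_k(t_k)=f_k$. For each $A>0$, the function $Au(x,t_k+A^{m-1}(t-t_k))$ solves the equation. Comparison with $A=e^{\pm\epsilon_k}$ gives
$$e^{-\epsilon_k}u(s_k^-)\le u_k(t_{k+1})\le e^{\epsilon_k}u(s_k^+),\qquad|s_k^\pm-t_{k+1}|\le C\theta_k^{1+b}.$$
For large $k$ these time shifts are smaller than $\theta_{k+1}^{1+3b/4}$. So Lemma 5.3 at $t_{k+1}$, with exponent $b/4$, gives
$$\big\|\log\big(u_k(t_{k+1})/f_{k+1}\big)\big\|_\infty\le C\theta_k^{b/4}.$$
By Lemma 4.1(1) and (2),
$$\mathcal B(f_{k+1})\le\mathcal B(u_k(t_{k+1}))+C\theta_k^{b/4}\le\mathcal B(f_k)+C\theta_k^{b/4}.$$
The errors are summable, so $\sup_k\mathcal B(f_k)<\infty$. Lemma 4.1(3) then gives $w(t_k)\asymp W_{T,1,0}(t_k)$, uniformly in $k$.

**Step 2: a radial limit.** Let $w^k$ be the normalization of $w$ at $(t_k,(T,1,0))$, and let $u^k=-\Delta w^k$. Then $w^k(0)\asymp\Psi$ uniformly. By comparison with self-similar potentials and (2.3), there is $s_0>0$, independent of $k$, such that
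$$w^k(s_0)\asymp\Psi,\qquad u^k(s_0)\le C\langle x\rangle^{-n-\eta}.$$
Along a subsequence, $u^k(s_0)$ converges weak-$*$ to a nonzero function $f$ with the same bound, and
$$\big\|\langle x\rangle^\sigma\big(w^k(s_0)-\Gamma f\big)\big\|_\infty\to0. \tag{6.1}$$
By (5.2), for fixed $x\ne0$ and large $k$,
$$|\log(w^k/\bar w^k)|\le C(T-t_k)^\beta/|x|.$$
The right side tends to zero because $\beta>0$. Hence $\Gamma f$ is radial, and so is $f$.

**Step 3: entering the stable neighbourhood.** Let $\hat w$ be the potential of the radial solution with datum $f$. By Lemma 4.2, it satisfies $\mathcal E(s_1,\pi)<\epsilon_0/2$ for some $s_1$ and $\pi$.

Since $\langle x\rangle^{-\sigma}$ is superharmonic, (6.1) and the maximum principle give
$$\big\|\langle x\rangle^\sigma\big(w^k(s_0+s_1)-\hat w(s_1)\big)\big\|_\infty\to0.$$
So for some large $k$, the solution $w^k(s_0+\cdot)$ satisfies $\mathcal E(s_1,\pi)<\epsilon_0$. By invariance under normalization, $w$ itself satisfies the hypothesis of Proposition 3.3. That proposition gives (1.2) with $z=0$. ∎
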